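# Discontinuous phase transitions in the long-range random-cluster model for every $q>2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the random-cluster model on $\mathbb Z^d$ with couplings proportional to $\max\{\|x\|,L\}^{-d-\alpha}$, where $0<\alpha<d/3$. We prove that if $L$ is large, or $\alpha$ is small, then the phase transition is discontinuous for *every* real $q>2$: at the critical point the wired measure percolates and the free measure has finite susceptibility. The conditions on $L$ and $\alpha$ do not depend on $q$, so the result covers transitions that are arbitrarily weakly first order. It establishes, for these models, the discontinuous half of the conjecture that the order of the transition changes at $q=2$ in high dimensions, and it includes interactions of finite variance in every dimension $d\ge7$. With no small parameter, we obtain the same conclusion on an interval $q\in(2,2+\varepsilon)$ whenever the critical Ising model satisfies the bubble condition. The proof adapts the scale-by-scale differential equations that Hutchcroft introduced for hierarchical percolation.

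## 1 Introduction

The first thing one wants to know about a phase transition is whether it is continuous. The random-cluster model places Bernoulli percolation ($q=1$), the Ising model ($q=2$) and the Potts models ($q=3,4,\ldots$) in one family, indexed by a real cluster weight $q\ge1$. Its transition is expected to be continuous below a threshold $Q$ and discontinuous above it. The threshold is $4$ on the square lattice [DST, DGHMT] and $2$ on the complete graph [BGJ]. Landau theory explains the second value: the free energy has a cubic term proportional to $q-2$, which destabilizes a would-be critical point once $q>2$. It is conjectured that $Q=2$ on $\mathbb Z^d$ for $d\ge6$ [Gri, Section 6.4], and renormalization group calculations predict the same down to $d=4$ [AP]. For interactions decaying like $\|x\|^{-d-\alpha}$, the role of the dimension should be played by $\max\{d,2d/\alpha\}$; see [H5] for background.

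Outside the plane, discontinuity has been proved by comparison with a limit in which the transition is strongly first order. Kotecký and Shlosman [KS] and Laanait et al. [LMMRS] treated large $q$. For integer $q\ge3$, Biskup and Chayes [BC] treated large $d$, and Gobron and Merola [GM] treated interactions of large finite range. Closest to our setting, Biskup, Chayes and Crawford [BCC] treated integer $q\ge3$ and sufficiently spread-out reflection positive interactions, including power laws with $\alpha$ small. In these last three works $q$ is fixed first and the model is chosen afterwards. To our knowledge, discontinuity throughout an interval $(2,2+\varepsilon)$ was not known for any translation-invariant interaction on $\mathbb Z^d$.

There is a good reason for this. As $q\downarrow2$ the transition merges with the Ising critical point, so a proof must control nearly critical behaviour on an unbounded number of scales. The usual tools are missing: the BK and Lebowitz inequalities are not available for $q>2$, and reflection positivity fails for non-integer $q$ [Bis].

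In this paper we prove discontinuity for all $q>2$ using the main idea of Hutchcroft's study of hierarchical percolation [H1]. He switches on the edges one scale at a time and views the moments of the cluster volume as an infinite system of ODEs. Under a *hydrodynamic condition*, which says that no single cluster matters on the current scale, the system closes and determines the growth of the moments. In low dimensions this growth contradicts an a priori bound. We reach a contradiction of the same kind, with $q>2$ in place of low dimension. The a priori bound, the proof that the hydrodynamic condition persists, and the source of the contradiction all have to be found anew.

### 1.1 The model

On a finite graph with couplings $t_e\ge0$, the **random-cluster measure** gives a set of edges $\omega$ probability proportional to
$$q^{k(\omega)}\prod_{e\in\omega}(e^{t_e}-1),$$
where $k(\omega)$ is the number of clusters. Parallel edges may be merged by adding their couplings. We write $K_x$ for the cluster of $x$ and $K=K_0$.

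Fix $d\ge1$ and a norm on $\mathbb R^d$. A **kernel of index $\alpha$** is a symmetric function $J:\mathbb Z^d\setminus\{0\}\to(0,\infty)$ with $\sum_xJ(x)=1$ such that, for some $A>0$ and $L\ge1$,
$$J(x)\ge A\max\{\|x\|,L\}^{-d-\alpha},\qquad\text{with equality when }\|x\|\ge L.$$
We write $J_{\alpha,L}$ for the kernel for which equality holds everywhere.

Let $\phi^0_{\Lambda,\beta,q}$ and $\phi^1_{\Lambda,\beta,q}$ be the free and wired measures on a finite set $\Lambda\subset\mathbb Z^d$ with couplings $\beta J(x-y)$. In the wired measure, $\Lambda^c$ is contracted to one vertex. Denote their infinite-volume limits by $\phi^0_{\beta,q}$ and $\phi^1_{\beta,q}$, and set
$$\theta(\beta)=\phi^1_{\beta,q}(|K|=\infty)=\inf_\Lambda\phi^1_{\Lambda,\beta,q}(0\leftrightarrow\Lambda^c),\qquad\chi(\beta)=\phi^0_{\beta,q}|K|=\sup_\Lambda\phi^0_{\Lambda,\beta,q}|K|.$$
The **critical point** is $\beta_c=\beta_c(q)=\inf\{\beta:\theta(\beta)>0\}$. It is positive and finite when $\alpha<d$.

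We use the following standard facts [ACCN; Gri, Chapters 3–5].

* **(P1)** For $q\ge1$ the measure satisfies the FKG inequality. It increases stochastically when couplings are raised or vertices are identified. Given $K$, the rest of the configuration is a random-cluster model on the complement of $K$, and so is dominated by the unconditioned model.
* **(P2)** For $q\ge2$, the measure with parameters $(\beta,q)$ lies stochastically between those with parameters $(2\beta/q,2)$ and $(\beta,2)$. Hence $\beta_c(2)\le\beta_c(q)\le\frac q2\beta_c(2)$.
* **(P3)** By convexity of the pressure, $\phi^0_{\beta,q}=\phi^1_{\beta,q}$ for all but countably many $\beta$. Hence $\chi(\beta)=\infty$ for $\beta>\beta_c$.

### 1.2 Results

**All cluster weights.** Our main theorem treats the whole range $q>2$ for one fixed interaction.

**Theorem 1.1.** *Fix $d\ge1$ and a norm on $\mathbb R^d$. There exists $\alpha_0>0$, and for each $0<\alpha<d/3$ there exists $L_0(\alpha)<\infty$, such that the following holds. Let $J=J_{\alpha,L}$ with $0<\alpha<d/3$, and suppose that either $L\ge L_0(\alpha)$ or $\alpha\le\alpha_0$. Then*
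$$\theta(\beta_c)>0\qquad\text{and}\qquad\chi(\beta_c)<\infty\tag{1.1}$$
*for every real $q>2$.*

In particular $\phi^0_{\beta_c,q}\ne\phi^1_{\beta_c,q}$, so ordered and disordered phases coexist at the critical point. When $d\ge7$ we may take $2<\alpha<d/3$. The interaction then has finite variance, and the model is expected to be in the nearest-neighbour universality class.

**Cluster weights near two.** Close to the Ising model we need no small parameter. We say that $J$ satisfies the **bubble condition** if $\sum_x\phi^0_{\beta_c(2),2}(0\leftrightarrow x)^2<\infty$.

**Theorem 1.2.** *Let $J$ be a kernel of index $0<\alpha<d/3$ that satisfies the bubble condition. There exists $\varepsilon>0$ such that (1.1) holds for every $q\in(2,2+\varepsilon)$.*

By the infrared bound, the hypothesis holds for $J(x)\propto\|x\|_1^{-d-\alpha}+A'\mathbf 1(\|x\|_1=1)$ for every $\alpha<d/3$ and $A'\ge0$ [FILS, AF, Pan]. The theorem therefore covers Dyson's chain with $\alpha<1/3$. It also covers the nearest-neighbour model on $\mathbb Z^7$ with an arbitrarily weak tail of finite variance.

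**Remark 1.3.** The value $2$ cannot be lowered. The Ising transition is continuous under the bubble condition [ADS], and this condition is also known for spread-out long-range models [HHS]. Moreover, (P2) and the mean-field lower bound on the Ising susceptibility give $\chi(\beta_c)\ge2q/((q-2)\beta_c(2))$, so the transitions above do become arbitrarily weak. We do not address continuity for $1<q<2$, or models of finite range.

### 1.3 Organization and proof overview

1. In Section 2 we cut off the interaction at distance $r$ and differentiate in $r$. The removed couplings have total weight $q\tau_r$ at each vertex, with $\tau_r$ of order $r^{-\alpha}$. The resulting equations are those of percolation, plus a term that rewards dense clusters.
2. In Section 3 we show that if $\theta(\beta)=0$, then the free energy of the cut-off model in a field $h$ is at most $h^2/(2q\tau_r)$, up to an error of roughly $r^{-d}$. The constant in this bound is exact. We use the bound to control the extra term.
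3. In Section 4 we show that the hydrodynamic condition persists once it holds at one large scale. If the model stayed critical on all scales, then $\mathbb E|K|$ would be very close to $1/\tau_r$ and $\mathbb E|K|^2$ would grow at least like $\tau_r^{-3}$. The quadratic term of the free energy would then exhaust the bound of Section 3, leaving no room for the cubic term, which is proportional to $(q-2)\mathbb E|K|^2$. So the model becomes subcritical at a bounded scale, and we show that it stays subcritical.
4. In Section 5 we check the starting hypotheses and prove the theorems. Section 6 lists open problems.

## 2 The cut-off model as a system of ODEs

From now on $J$ is a kernel of index $\alpha<d/3$ and $q\ge2$. Fix $\kappa\in(0,1/100]$ with $\alpha\le d/3-10d\kappa$, and set
$$a=d/3-9d\kappa,\qquad p=1-1/q\in[1/2,1),\qquad q_0=10^5.$$

**Notation.** The constants $c$, $C$, $C_0$, $R_0$, and those implicit in $O(\cdot)$, depend only on $d$, the norm and $\kappa$ unless stated otherwise. All scales $r$ are at least $R_0$, which we enlarge finitely many times without comment. We drop the subscript $r$ when it is clear.

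### 2.1 The cut-off

We use the cut-off from Hutchcroft's Euclidean version [H4] of [H1]. For $r\ge L$ let
$$J_r(x)=J(x)-A\max\{\|x\|,r\}^{-d-\alpha}.$$
This is non-negative, vanishes for $\|x\|\ge r$, and increases to $J$ as $r\to\infty$. Let $v_r$ be the number of lattice points with $0<\|x\|\le r$, and let $j_r$ be the uniform probability measure on them. If $v_*$ is the volume of the unit ball, then $v_r=(1+O(1/r))v_*r^d$ and
$$T_r:=\sum_x(J-J_r)(x)=(d+\alpha)A\int_r^\infty v_tt^{-d-\alpha-1}\,dt=\bigl(1+O(1/r)\bigr)\frac{d+\alpha}{\alpha}Av_*r^{-\alpha}.\tag{2.1}$$
Define
$$D_r=\beta T_r,\qquad\tau_r=D_r/q,\qquad\delta_r=r^{-\kappa}.$$
We use $s=-\log T_r$ as time and denote $s$-derivatives by dots. Everything we differentiate is continuous and piecewise $C^1$. We have
$$\beta\dot J_r=D_rj_r,\qquad\dot D=-D,\qquad\frac{ds}{d\log r}=\bigl(1+O(1/r)\bigr)\alpha\le a.\tag{2.2}$$
Throughout Sections 3 and 4 we work on scales $r\ge r_0$, where $r_0$ is a starting scale satisfying
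$$r_0\ge\max\{L,R_0\}\qquad\text{and}\qquad D_{r_0}\ge r_0^{-a}\log q.\tag{2.3}$$
By (2.2), we then have $D_r\ge r^{-a}\log q$ for every $r\ge r_0$.

We write $\mathbb P_r$ and $\mathbb E_r$ for the random-cluster measure with couplings $\beta J_r$ on the torus $\mathbb T=(\mathbb Z/n\mathbb Z)^d$, and set $M_k=\mathbb E_r|K|^k$. Each argument involves a bounded range of $r$. The phrase "for large $n$" means that $n$ is a factorial that is large in terms of this range. No constant depends on $n$.

At scale $r$ we partition $\mathbb T$ into cubes $Q$ of side $\lceil r^{1-\kappa}\rceil$. The cubes within distance $r$ of a given cube have total volume at most $(1+C\delta)v_r$. By the AM–GM inequality, every $S\subseteq\mathbb T$ therefore satisfies
$$w(S):=\sum_{x,y\in S}j_r(x-y)\le(1+C\delta)\sum_Q\frac{|S\cap Q|^2}{|Q|}.\tag{2.4}$$

### 2.2 Differential inequalities

The next lemma replaces the moment equations of the multiplicative coalescent used in [H1].

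**Lemma 2.1.** *Let $Y:\mathbb N\to[0,\infty)$ be non-decreasing, and let $K'$ be an independent copy of $K$. Then*
$$\frac d{ds}\mathbb EY(|K|)\le\tau\,\mathbb E\Bigl[|K|\bigl(Y(|K|+|K'|)-Y(|K|)\bigr)\Bigr]+\frac{pD}2\,\mathbb E\bigl[Y(|K|)w(K)\bigr].\tag{2.5}$$
*Moreover,*
$$\dot M_1\le\tau M_1^2+DM_3/v_r\qquad\text{and}\qquad\dot M_2\ge3\tau(M_1M_2-M_4/v_r).\tag{2.6}$$

*Proof of Lemma 2.1.* Raising $t_{xy}$ infinitesimally amounts to adding a parallel edge of infinitesimal weight. Opening this edge multiplies $q^{k(\omega)}$ by $q^{-1}+p\mathbf 1(x\leftrightarrow y)$. Thus the partition function $Z$ and any function $F$ of the cluster partition satisfy
$$\frac{\partial\log Z}{\partial t_{xy}}=\frac1q+p\,\mathbb P(x\leftrightarrow y),\qquad\frac{\partial\,\mathbb EF}{\partial t_{xy}}=\frac1q\mathbb E[F(\omega\cup xy)-F(\omega)]+p\operatorname{Cov}\bigl(F,\mathbf 1(x\leftrightarrow y)\bigr).\tag{2.7}$$
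Take $F=Y(|K|)$, multiply by $Dj_r(x-y)$, and sum over unordered pairs. The first term gives
$$\tau\sum_{x,y}j_r(x-y)\,\mathbb E\Bigl[\mathbf 1(x\in K,\,y\notin K)\bigl(Y(|K|+|K_y|)-Y(|K|)\bigr)\Bigr],\tag{2.8}$$
which by (P1) is at most the first term of (2.5). Also by (P1), $\mathbb P(x\leftrightarrow y\mid K)\le\mathbb P(x\leftrightarrow y)$ unless $x,y\in K$. So the covariance is at most $\mathbb E[Y(|K|)\mathbf 1(x,y\in K)]$, and (2.5) follows. The bound on $\dot M_1$ follows from (2.5) since $w(K)\le|K|^2/v_r$.

For $Y(k)=k^2$ we discard the covariances, which are non-negative by FKG. By translation invariance, (2.8) equals
$$\tau\sum_yj_r(y)\,\mathbb E\bigl[\mathbf 1(0\not\leftrightarrow y)\bigl(2|K|^2|K_y|+|K||K_y|^2\bigr)\bigr].$$
Without the indicator the sum is at least $3M_1M_2$, by FKG. The terms with $0\leftrightarrow y$ contribute at most $3M_4/v_r$. ∎

The last term of (2.5) is absent for percolation. It involves two more powers of $|K|$ than the left-hand side, so it cannot be handled by moment estimates alone.

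## 3 A quadratic bound on the free energy

### 3.1 The bound

Given a field $\mathbf h:\mathbb T\to[0,\infty)$, join each $x$ to a ghost vertex $\mathfrak g$ with coupling $\mathbf h_x$. Let $\mathbb P^{\mathbf h}$ and $Z(\mathbf h)$ be the resulting measure and partition function, and write $\mathbf h(S)=\sum_{x\in S}\mathbf h_x$. Summing over the ghost edges gives
$$\Phi(\mathbf h):=\frac1p\Bigl[\log\frac{Z(\mathbf h)}{Z(0)}-\frac{\mathbf h(\mathbb T)}q\Bigr]=\frac1p\log\mathbb E\exp\Bigl[p\sum_Sf(\mathbf h(S))\Bigr],$$
where the sum is over clusters $S$ and
$$f(x)=\frac1p\Bigl[\log\frac{e^x+q-1}q-\frac xq\Bigr],\qquad f'(x)=\frac{e^x-1}{e^x-1+q}.$$
The function $f$ is convex and non-negative, with $f(0)=0$. For $x\ge0$,
$$pf(x)\ge px-\log q,\qquad f(x)\ge\sqrt{x^2+4q^2}-2q,\qquad f(x)\ge\frac{x^2}{2q}\Bigl(1-\frac x3\Bigr).\tag{3.1}$$
The first bound is immediate. The second follows by integrating $f'(x)\geq x/\sqrt{x^2+4q^2}$, which holds because $e^x-1\ge\max\{x,x^2/2\}$. The third follows by integrating $f'(x)\ge x/(x+q)\geq x/q-x^2/q^2$.

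For a constant field $h$, let $\psi_r(h)=\Phi(h)/|\mathbb T|$. By (2.7), $\partial\Phi/\partial\mathbf h_x=\mathbb P^{\mathbf h}(x\leftrightarrow\mathfrak g)$, so $\psi'(h)=\mathbb P^h(0\leftrightarrow\mathfrak g)\le1$. Jensen's inequality and convexity give
$$\psi(h)\ge\mathbb E\bigl[f(h|K|)/|K|\bigr]\ge f(h).\tag{3.2}$$
Define the **excess** $\mathcal E_r=\sup_{m\ge0}[2\psi_r(D_rm)/D_r-m^2]\in[0,1]$, so that
$$\psi(h)\le\frac{h^2}{2D}+\frac{D\mathcal E}2\qquad\text{for all }h\ge0.\tag{3.3}$$

We measure errors using
$$z_r=\frac{\log q}{D_rr^{d-d\kappa}},\qquad\zeta_r=\min\{qz_r,\sqrt{z_r}\},\qquad\rho_r=r^{2\kappa}\sqrt{\zeta_r}.$$
The second entry in the minimum is needed only for large $q$. By (2.2) and (2.3), $z_r\le r^{-d/2}$ and $z_t\le z_r(t/r)^{-d/2}$ for $t\ge r$. Consequently
$$z_r\le\zeta_r\le r^{-d/4},\qquad\rho_r\le r^{-d/10},\qquad\int_{s(r)}^\infty X\,ds\le CX_r\quad\text{for }X=\delta,\zeta,\rho.\tag{3.4}$$

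We say that the model is **controlled up to $R$** if $\mathcal E_r\le r^\kappa\zeta_r$ and $D_r\le8\log q$ for every $r\in[r_0,R]$.

**Proposition 3.1.** *Suppose that $\theta(\beta_*)=0$ and that (2.3) holds at $\beta_*$. For each $R\ge r_0$ there exists $\beta_1>\beta_*$ such that, for all $\beta\in[\beta_*,\beta_1]$ and large $n$, the model is controlled up to $R$.*

The principle is that too much order on one scale would survive to all larger scales, as in the percolation arguments of Berger [Ber] and Hutchcroft [H3]. We implement it through the Hamilton–Jacobi equation of mean-field theory (see [New]), which here becomes an inequality. The conclusion is a relative of the mean-field bounds of [BC, BCC]. We need three lemmas. The first has the form of a chessboard estimate [FILS], but uses only monotonicity.

**Lemma 3.2.** *$\Phi(\mathbf h)\le\sum_x\psi(\mathbf h_x)$ for every $\mathbf h:\mathbb T\to[0,\infty)$.*

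*Proof of Lemma 3.2.* By (P1),
$$\frac d{dt}\Phi(\mathbf h\wedge t)=\sum_{x:\mathbf h_x>t}\mathbb P^{\mathbf h\wedge t}(x\leftrightarrow\mathfrak g)\le\sum_{x:\mathbf h_x>t}\psi'(t).$$
Integrate over $t\ge0$. ∎

**Lemma 3.3.** *The average $V_r=\sum_yj_r(y)\mathbb P_r(0\leftrightarrow y)$ satisfies $V\le(1+C\delta)\mathcal E+C\zeta$.*

*Proof of Lemma 3.3.* Fix a cube $Q$. For each cluster $S$ let $u_S=|S\cap Q|/|Q|$, and let $X^2=\sum_Su_S^2$. Since $V=|\mathbb T|^{-1}\mathbb E\sum_Sw(S)$, (2.4) gives $V\le(1+C\delta)\mathbb EX^2$.

Suppose that a random variable $N\ge0$ and a constant $b\ge0$ satisfy
$$p\sum_Sf(h|S\cap Q|)\ge ph|Q|N-b\qquad\text{for all }h\ge0.$$
Apply Lemma 3.2 to the field $Dm\mathbf 1_Q$. Together with (3.3) and Markov's inequality, this gives
$$\mathbb P(N\ge m)\le\exp\bigl[b-\tfrac12pD|Q|(m^2-\mathcal E)\bigr].$$
Integrating, we obtain
$$\mathbb EN^2\le\mathcal E+\frac{2(b+1)}{pD|Q|}\le\mathcal E+\frac{4(b+1)z}{\log q}.$$

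We use this twice. The function $t\mapsto\sqrt{t+4q^2}-2q$ is subadditive, so by (3.1) we may take $N=X$ and $b=2q$. This gives $\mathbb EX^2\le\mathcal E+Cqz$.

Alternatively, let $N$ be the sum of those $u_S$ that exceed $\sqrt z$. There are at most $z^{-1/2}$ of them, so by (3.1) we may take $b=z^{-1/2}\log q$. Since $X^2\le N^2+\sqrt z$, this gives $\mathbb EX^2\le\mathcal E+C\sqrt z$. ∎

**Lemma 3.4.** *Suppose that $\theta(\beta_*)=0$ and let $m>0$. There exist $h_*>0$ and $\beta_1>\beta_*$ such that, for all $\beta\le\beta_1$, all $r\geq L$ and large $n$,*
$$\psi_r(h)\le mh+\frac{h^2}{4h_*}\qquad\text{for all }h\ge0.$$

*Proof of Lemma 3.4.* Choose a finite $\Lambda$ with $\phi^1_{\Lambda,\beta_*,q}(0\leftrightarrow\Lambda^c)<m$. This concerns a finite graph, so the inequality survives if we raise $\beta_*$ to some $\beta_1$ and add some $h_*>0$ to the coupling between each vertex and $\Lambda^c$. Identifying $\mathbb T\setminus\Lambda$ with $\mathfrak g$ and using (P1), we get $\psi_r'(h)\le m$ for $h\le h_*$. Since $\psi'\le1$, it follows that $\psi_r(h)\le mh+(h-h_*)_+$. Finally, $(h-h_*)_+\le h^2/(4h_*)$. ∎

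*Proof of Proposition 3.1.* Choose $m>0$ so that $m^2\le\zeta_R$ for all $\beta\le2\beta_*$. Let $h_*$ and $\beta_1\le2\beta_*$ be as in Lemma 3.4, and choose $R'\ge R$ with $2\beta_*T_{R'}\le h_*$. Then
$$\mathcal E_{R'}\le\sup_{\mu\ge0}(2m\mu-\mu^2/2)=2m^2.$$

By (2.7) and FKG, with connections allowed to pass through the ghost,
$$\partial_s\psi(h)=\frac D2\sum_yj_r(y)\bigl[\mathbb P^h(0\leftrightarrow y)-\mathbb P(0\leftrightarrow y)\bigr]\ge\frac D2\bigl(\psi'(h)^2-V\bigr).$$
Since $\dot D=-D$, for each fixed $\mu\ge0$ we get
$$\frac d{ds}\bigl[2\psi(D\mu)-D\mu^2\bigr]\ge D\bigl(\psi'(D\mu)-\mu\bigr)^2-DV\ge-DV.$$
Hence $D_r\mathcal E_r\le H_r:=D_{R'}\mathcal E_{R'}+\int_{s(r)}^{s(R')}DV\,ds$. By Lemma 3.3,
$$\frac d{ds}\frac HD=\frac HD-V\ge-C\delta\,\frac HD-C\zeta.$$
Grönwall's inequality, run backwards from $R'$, and (3.4) now give $\mathcal E_r\le C(m^2+\zeta_r)\le r^\kappa\zeta_r$ for $r\in[r_0,R]$.

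In particular $\mathcal E_r\le1/2$. On the other hand, (3.1) and (3.2) give $\psi(D)\ge D-2\log q$, so $\mathcal E\ge1-4(\log q)/D$. Thus $D\le8\log q$. ∎

### 3.2 Dense clusters

We now bound the last term of (2.5). Call a pair of positive numbers $(\hat D,\hat\rho)$ **admissible at scale $r$** if
$$\psi_r(h)\le\frac{h^2}{2\hat D}\quad\text{for all }h\ge\hat D\hat\rho,\qquad\text{and}\qquad\hat D\hat\rho^2|Q|\ge r^{3\kappa}\log q.$$

If the model is controlled up to $R$, then $((1-\delta_r)D_r,\rho_r)$ is admissible at each $r\in[r_0,R]$. Indeed, the first condition follows from (3.3) and $\mathcal E\le\delta^3\rho^2$, and the second follows from $\zeta\ge z$.

**Proposition 3.5.** *There is a constant $C_0$ with the following property. Let $(\hat D,\hat\rho)$ be admissible at scale $r$, and set $\lambda=(1+C_0\delta)D/\hat D$. If $h>0$ and $Y$ is a random variable with $0\le Y\le e^{h|K|}$, then*
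$$\frac{pD}2\mathbb E[Yw(K)]\le2D\hat\rho\,\mathbb E[|K|Y]+\lambda\,\mathbb E\bigl[Y(h|K|-2)_+\bigr]+\lambda e^{-r^\kappa}.$$

*Proof of Proposition 3.5.* Call a cube *dense* if $u_Q:=|K\cap Q|/|Q|\ge\hat\rho$. Set
$$W=\frac{p\hat D}2\sum_{Q\text{ dense}}|Q|u_Q^2,\qquad U=(1-\delta)W-p\hat D\hat\rho|K|.$$
We claim that
$$\mathbb E\bigl[e^U\mathbf 1(W>0)\bigr]\le e^{-2-r^\kappa}.\tag{3.5}$$
We may assume $\hat\rho\le1$, since otherwise $W=0$. Admissibility then gives $p\hat D\hat\rho\ge1/|Q|$.

Fix distinct cubes $Q_1,\ldots,Q_k$ and numbers $u_i\ge\hat\rho$, and put $W_0=\frac12p\hat D|Q|\sum_iu_i^2$. Let $\mathbf h=\sum_i\hat Du_i\mathbf 1_{Q_i}$. Lemma 3.2 and admissibility give $p\Phi(\mathbf h)\le W_0$. On the event that $u_{Q_i}=u_i$ for all $i$, (3.1) gives $pf(\mathbf h(K))\ge2W_0-\log q$. This event therefore has probability at most $qe^{-W_0}$.

To sum over the positions of the dense cubes, choose a point of $K$ in each. List these points $x_1,\ldots,x_k$ in the order they are met by a depth-first traversal of a spanning tree of $K$ started at $x_0=0$. Edges have length at most $r$, so $\sum_i\operatorname{dist}(x_{i-1},x_i)\le2r|K|$. Each $u_i$ takes at most $|Q|$ values, and each dense cube contributes at least $\frac14r^{3\kappa}\log q$ to $W$. Hence
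$$\mathbb E\bigl[e^U\mathbf 1(W>0)\bigr]\le q\sum_{k\ge1}\Bigl(|Q|\,q^{-r^{2\kappa}/4}\sum_{x\in\mathbb Z^d}e^{-\|x\|/(2r|Q|)}\Bigr)^k\le q\sum_{k\ge1}\bigl(r^Cq^{-r^{2\kappa}/4}\bigr)^k.$$
This proves (3.5), uniformly in $q\ge2$.

Splitting the sum in (2.4) according to whether $Q$ is dense gives
$$\frac{pD}2w(K)\le(1+C\delta)\Bigl(\frac{D\hat\rho}2|K|+\frac D{\hat D}W\Bigr)\le2D\hat\rho|K|+\lambda U_+\mathbf 1(W>0)$$
for a suitable $C_0$. Finally, write $\xi=h|K|$. Then $U_+\le(\xi-2)_++e^{U-\xi+2}$, so $YU_+\le Y(\xi-2)_++e^{U+2}$. The proposition follows from (3.5). ∎

## 4 The hydrodynamic condition and its consequences

Define
$$g_r(h)=\mathbb E_r\bigl[e^{h|K|}-1\bigr],\qquad G_r(h)=\mathbb E_r\bigl[e^{h|K|}-1-h|K|\bigr].$$

**Definition 4.1.** The **hydrodynamic condition** holds at scale $r$ if $\tau_rG_r(h)\le\kappa h/20$ for $h=\tau_r^2r^{-\kappa}$. The **escape condition** holds at scale $r$ if $\tau_rg_r(h)\le h/4$ for some $h\ge r^\kappa D_r\rho_r$.

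The first condition says that clusters are rarely much larger than $\tau^{-2}$. Since $d>3\alpha$, this is far below the size $(r^d/\tau)^{1/2}$ at which two nearby clusters are likely to be joined by an edge of scale $r$. It is thus a quantitative form of the condition in [H1]. The second condition says that the edges still to be added are subcritical for the current clusters.

### 4.1 Persistence

Suppose that $q\le q_0$, and define
$$h_r=\tau_{r_0}^2r_0^{-\kappa}(\tau_r/\tau_{r_0})^{2+\kappa},\qquad\gamma_r=\frac{\tau_rG_r(h_r)}{h_r},\qquad\varepsilon_r=\frac{D_r\rho_r}{h_r}.$$
We have $\tau\ge cr^{-a}$ and $h\ge\tau^2r^{-\kappa-a\kappa}$, so $1/h$ and $\tau/h$ are at most $r^C$. Using $3a-d=-27d\kappa$ and $\zeta\le qz$, we also get
$$\frac\tau{h^2r^d}\le Cr^{-24d\kappa},\qquad\varepsilon^2\le Cr^{5d\kappa}\frac\tau{h^2r^d}\le r^{-18d\kappa}.\tag{4.1}$$

**Proposition 4.2.** *Suppose that $q\le q_0$, that the model is controlled up to $R$, and that the hydrodynamic condition holds at $r_0$. Then $\gamma_r\le\kappa/20$ for every $r\in[r_0,R]$.*

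*Proof of Proposition 4.2.* It suffices to show that $\dot\gamma<0$ whenever $\gamma=\kappa/20$. By (3.1), (3.2) and (3.3),
$$\tau(M_1-hM_2/3)\le1+(D/h)^2\mathcal E\le1+\varepsilon^2.$$
Since $G\ge h^2M_2/2$, this gives $\tau M_1\le1+\gamma+\varepsilon^2$. Therefore
$$\tau M_1\le u:=\tau g/h=\tau M_1+\gamma\le1+\kappa/9.$$

Write $\xi=h|K|$, $\Upsilon(x)=e^x-1-x$ and $P=\mathbb E[\xi(e^\xi-1)]$. For $x,x'\ge0$ we have
$$\Upsilon(x+x')-\Upsilon(x)=(e^x-1)(e^{x'}-1)+\Upsilon(x'),\qquad0\le\Upsilon(x)(x-2)_+\le x(e^x-1)-2\Upsilon(x).$$
In particular $P\ge2G$. Apply (2.5) and Proposition 3.5 with $Y=\Upsilon(\xi)$ and the pair $((1-\delta)D,\rho)$, for which $\lambda=1+O(\delta)$. Since $\dot h=-(2+\kappa)h$, the total derivative of $G=G_r(h_r)$ satisfies
$$\begin{aligned}\dot G&\le-(2+\kappa)P+uP+\tau M_1G+2\varepsilon P+\lambda(P-2G)+\lambda e^{-r^\kappa}\\&\le(u+2\varepsilon+\lambda-2-\kappa)(P-2G)+(3u+4\varepsilon-4-2\kappa)G+2e^{-r^\kappa}.\end{aligned}$$
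The coefficient of $P-2G$ is negative. The factor $\tau/h$ has logarithmic derivative $1+\kappa$, so
$$\dot\gamma\le(3u-3-\kappa+4\varepsilon)\gamma+r^Ce^{-r^\kappa}\le-\tfrac12\kappa\gamma+r^Ce^{-r^\kappa}<0.\qquad∎$$

The exact constant in (3.3) is what makes $\lambda$ close to $1$ here. A worse constant would force $h_r$ to decay faster and would shrink the range of $\alpha$.

### 4.2 The cubic term

The next proposition is the only step that fails at $q=2$.

**Proposition 4.3.** *Let $2<q\le q_0$. There exists $R_*=R_*(J,q,r_0,\kappa)$, not depending on $\beta$ or $n$, with the following property. If the model is controlled up to $R_*$ and the hydrodynamic condition holds at $r_0$, then the escape condition holds at some scale in $[r_0,R_*]$.*

*Proof of Proposition 4.3.* Let $r'\ge r_0$ be a large number, to be chosen at the end. Choose $R_*\ge r'$ so that $8T_{R_*}\le(r')^{-24d\kappa}T_{r'}$. By Proposition 4.2, $\gamma\le\kappa/20$ on $[r_0,R_*]$.

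If $\tau M_1\le1/8$ at some scale in this interval, then $\tau g(h_r)/h_r=\tau M_1+\gamma\le1/4$ there, and the escape condition holds by (4.1). So assume, for a contradiction, that $\tau M_1>1/8$ throughout $[r_0,R_*]$.

*The first moment.* We have $M_3\le6G/h^3\le1/(\tau h^2)$. Thus (2.6) and (4.1) give
$$\frac d{ds}\frac1{M_1}\ge-\tau\bigl(1+Cr^{-24d\kappa}\bigr).$$
Integrating from $r$ to $R_*$ yields $1/M_1(r)\le8\tau_{R_*}+\tau_r(1+Cr^{-24d\kappa})$. Hence
$$\tau_rM_1(r)\ge1-Cr^{-24d\kappa}\qquad\text{for }r\in[r_0,r'].\tag{4.2}$$

*The second moment.* For $x\ge0$ we have $x^4\le r^{2\kappa}x^2+e^{-r^\kappa/2}\Upsilon(x)$. Using $\tau G\le h$ and $M_2\ge1$, we get
$$\frac{M_4}{v_rM_1M_2}\le\frac{8\tau r^{2\kappa}}{v_rh^2}+8h^{-3}e^{-r^\kappa/2}\le Cr^{-22d\kappa}.$$
So (2.6) and (4.2) give $\frac d{ds}\log M_2\ge3-Cr^{-22d\kappa}$ on $[r_0,r']$. The error is integrable, so $M_2\ge c(\tau_{r_0}/\tau_r)^3$. It follows that
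$$\tau_rh_rM_2(r)\ge c\,\tau_{r_0}^3r_0^{-\kappa}(\tau_r/\tau_{r_0})^\kappa\ge c\,r_0^{-3a-\kappa}r^{-a\kappa}\qquad\text{for }r\in[r_0,r'].\tag{4.3}$$

*The free energy.* Taylor expansion gives
$$f(x)=\frac{x^2}{2q}\Bigl(1+\frac{q-2}{3q}x+O(x^2)\Bigr)\qquad\text{as }x\downarrow0.$$
Since $q>2$, there exists $c_q\in(0,1)$ such that $f(x)\ge\frac{x^2}{2q}(1+c_qx)$ for $0\le x\le c_q$. Apply (3.2) and (3.3) at scale $r=r'$ with the field $\delta h$. Writing $\xi=h|K|$ and using $\mathcal E\le\delta^3\rho^2$, we obtain
$$\tau\,\mathbb E\bigl[|K|(1+c_q\delta\xi)\mathbf 1(\xi\le c_qr^\kappa)\bigr]\le1+\Bigl(\frac D{\delta h}\Bigr)^2\mathcal E\le1+\varepsilon^2.$$
If $r'$ is large in terms of $q$, then $x(1+x)\le e^{-x/2}\Upsilon(x)$ for $x>c_qr^\kappa$. Removing the indicator therefore increases the left-hand side by at most $\gamma e^{-c_qr^\kappa/2}$. Thus
$$\tau M_1+c_q\delta\,\tau hM_2\le1+2r^{-18d\kappa}.$$
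Combining this with (4.2) and (4.3) gives
$$c_q\,r_0^{-3a-\kappa}(r')^{-\kappa-a\kappa}\le C(r')^{-18d\kappa}.$$
Since $\kappa+a\kappa\le2d\kappa$, this is false once $r'$ is large in terms of $q$ and $r_0$. ∎

### 4.3 After the escape

We now show that the edges added after the escape cannot create large clusters. Since we will apply this slightly above a value of $\beta$ at which $\theta$ vanishes, we assume control only up to a finite scale $r_2$. A cruder hypothesis takes over from there.

**Proposition 4.4.** *Let $r_0\le r_1\le r_2\le R$ and $0<m\le r_1^{-d}$. Suppose that the model is controlled up to $r_2$, that the escape condition holds at $r_1$, and that $(D_{r_2},4m)$ is admissible at every scale in $[r_2,R]$. Then $M_1(R)\le1/\tau_{r_1}$.*

*Proof of Proposition 4.4.* We use the subscripts $1$ and $2$ for the values of $D$, $\tau$, $\rho$ and $s$ at $r_1$ and $r_2$. Let $h_1$ witness the escape condition. Since $D_1\le8\log q$, we have $\rho_1\ge\sqrt{z_{r_1}}\ge r_1^{-d}\ge m$.

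We use the admissible pair $(\hat D,\hat\rho)=((1-\delta)D,\rho)$ below $r_2$, and $(D_2,4m)$ from $r_2$ on. Let $\lambda\le2$ be as in Proposition 3.5, and put $I(s)=\exp(-\int_{s_1}^s\lambda)$. We have $\lambda\le1+C\delta$ before $s_2$, and $\lambda\le2e^{s_2-s}$ afterwards. Hence
$$I\ge c\max\{D,D_2\}/D_1.\tag{4.4}$$

Let $g_*=h_1/(3\tau_1)$, and define
$$h(s)=I(s)\Bigl[h_1-\int_{s_1}^s\Bigl(\tau g_*+\frac{2D\hat\rho}I\Bigr)\Bigr].$$
The first term of the integrand contributes at most $h_1/3$. By (3.4) and (4.4), the second contributes at most
$$CD_1(\rho_1+m)\le Cr_1^{-\kappa}h_1\le h_1/6.$$
Thus $h\ge Ih_1/2>0$. Also $\dot h=-\lambda h-\tau Ig_*-2D\hat\rho$.

Write $\xi=h|K|$ and $g=g_r(h(s))$. Note that $(e^x-1)(x-2)_+\le xe^x-(e^x-1)$ for $x\ge0$. So (2.5) and Proposition 3.5, with $Y=e^\xi-1$, give
$$\begin{aligned}\dot g&\le\bigl(\dot h+\tau g+2D\hat\rho+\lambda h\bigr)\,\mathbb E[|K|e^\xi]-\lambda g+\lambda e^{-r^\kappa}\\&=\tau(g-Ig_*)\,\mathbb E[|K|e^\xi]-\lambda g+\lambda e^{-r^\kappa}.\end{aligned}$$
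For as long as $g\le Ig_*$, we therefore have $\frac d{ds}(g/I)\le2e^{-r^\kappa}/I\le Cr^ae^{-r^\kappa}$. Integrating gives
$$\frac gI\le\frac{h_1}{4\tau_1}+e^{-r_1^\kappa/2}<g_*,$$
where the last inequality uses $h_1/\tau_1\ge\rho_1\ge r_1^{-d}$. By continuity, $g<Ig_*$ on all of $[r_1,R]$. Finally, $M_1\le g/h\le2g_*/h_1\le1/\tau_1$. ∎

## 5 Proofs of the main theorems

The results so far reduce the problem to a condition at a single scale.

**Proposition 5.1.** *Let $q>2$. Suppose that there are a scale $r_0$ and an open interval $\mathcal I\ni\beta_c$ such that, for every $\beta\in\mathcal I$, (2.3) holds and one of the following holds for large $n$:*

1. *$q\le q_0$ and the hydrodynamic condition holds at $r_0$;*
2. *$q>q_0$ and the escape condition holds at $r_0$.*

*Then $\theta(\beta_c)>0$ and $\chi(\beta_c)<\infty$.*

*Proof of Proposition 5.1.* Let $R_*$ be as in Proposition 4.3 in the first case, and let $R_*=r_0$ in the second. We claim that
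$$\text{if }\beta_*\in\mathcal I\text{ and }\theta(\beta_*)=0,\text{ then }\chi(\beta)\le\frac q{\beta_*T_{R_*}}\text{ for some }\beta>\beta_*.\tag{5.1}$$

Apply Lemma 3.4 with $m=R_*^{-d}$ to obtain $h_*$. Choose $r_2\ge R_*$ so that $2\beta_*T_{r_2}\le h_*$ and $m^2r_2^{d/2}\ge1$. Then choose $\beta\in\mathcal I\cap(\beta_*,2\beta_*]$ close enough to $\beta_*$ that Lemma 3.4 applies, and that Proposition 3.1 gives control up to $r_2$.

Fix any $R\ge r_2$ and take $n$ large. We check that $(D_{r_2},4m)$ is admissible at each $r\in[r_2,R]$. For $h\ge4mD_{r_2}$, both terms in Lemma 3.4 are at most $h^2/(4D_{r_2})$. Moreover,
$$D_{r_2}(4m)^2|Q|\ge m^2r^{d-d\kappa-a}\log q\ge r^{3\kappa}\log q.$$
The escape condition holds at some $r_1\le R_*$, by hypothesis or by Proposition 4.3. Proposition 4.4 therefore gives $M_1(R)\le1/\tau_{R_*}\le q/(\beta_*T_{R_*})$.

By (P1), the same bound holds for the free measure with couplings $\beta J_R$ on any finite $\Lambda\subset\mathbb Z^d$. Letting $R\to\infty$ and then $\Lambda\uparrow\mathbb Z^d$ proves (5.1).

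If $\theta(\beta_c)=0$, then (5.1) with $\beta_*=\beta_c$ contradicts (P3). So $\theta(\beta_c)>0$. The function $\chi$ is non-decreasing and left-continuous, being a supremum of continuous non-decreasing functions. Letting $\beta_*\uparrow\beta_c$ in (5.1) therefore gives $\chi(\beta_c)<\infty$. ∎

### 5.1 All cluster weights

We start the flow with a standard spanning tree estimate.

**Lemma 5.2.** *On a finite graph whose couplings sum to at most $t$ at each vertex, $\mathbb P(|K|=k)\le y^{k-1}$ for every $k\ge1$, where $y=te^{1+t}/q\le e^{2t}/q$.*

*Proof of Lemma 5.2.* Let $S\ni0$ have $k\ge2$ vertices. The partition function is at least $q^k$ times that of the graph with $S$ removed. So $\mathbb P(K=S)$ is at most $q^{1-k}$ times the total edge weight of the connected graphs on $S$. Each such graph contains a spanning tree $\mathcal T$, so this weight is at most $e^{tk/2}\sum_{\mathcal T}\prod_{e\in\mathcal T}t_e$. By Cayley's formula, the sum of these products over $S$ and $\mathcal T$ is at most $k^{k-2}t^{k-1}/(k-1)!\le(et)^{k-1}$. The claim follows since $k/2\le k-1$. ∎

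*Proof of Theorem 1.1.* We first find $r_0\ge\max\{L,R_0\}$ with
$$T_{r_0}\ge1-10^{-4}.\tag{5.2}$$
Given $\alpha$, choose $\kappa$ and set $L_0=R_0$. If $L\ge L_0$, take $r_0=L$, so that $J_{r_0}=0$ and $T_{r_0}=1$.

For small $\alpha$ we can use $\kappa=1/100$, so that $R_0$ does not depend on $\alpha$, and only the case $L<R_0$ remains. Take $r_0=R_0$. Then (2.1) and $T_{r_0}\le1$ give $A\le C\alpha$, so $1-T_{r_0}\le Av_{r_0}\le C\alpha$. This gives (5.2) for $\alpha\le\alpha_0$.

Let $\mathcal I=(\frac14\log q,\,17\log q)$. By (5.2), condition (2.3) holds for every $\beta\ge\frac14\log q$. Lemma 5.2 shows that $\chi(\beta)<\infty$ for $\beta<\frac12\log q$, so $\beta_c\ge\frac12\log q$ by (P3). If $\beta\ge\frac14\log q$ and $\theta(\beta)=0$, then Proposition 3.1 gives $\beta T_{r_0}\le8\log q$. So $\beta_c\le16\log q$, and $\beta_c\in\mathcal I$.

Fix $\beta\in\mathcal I$ and work at scale $r_0$. The couplings at each vertex sum to $t\le17\cdot10^{-4}\log q$.

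If $q\le q_0$, then $y\le0.03$ in Lemma 5.2, so $G(h)\le Ch^2$ for $h\le1$. Also $\tau\le7$. For $h=\tau^2r_0^{-\kappa}$ we get $\tau G(h)/h\le Cr_0^{-\kappa}\le\kappa/20$. This is the hydrodynamic condition.

If $q>q_0$, then $y\le q^{-3/4}$. Take $h=\frac12\log q$. Then $g(h)\le e^h/(1-ye^h)\le2\sqrt q$, so
$$\frac{\tau g(h)}h\le\frac{68}{\sqrt q}\le\frac14,\qquad\frac hD\ge\frac1{34}\ge r_0^\kappa\rho_{r_0},$$
using (3.4). This is the escape condition. Proposition 5.1 completes the proof. ∎

### 5.2 Cluster weights near two

For Theorem 1.2 we verify the hydrodynamic condition for the Ising model and transfer it using (P2). We need the following known results.

Let $\Gamma(x-y)=\langle\sigma_x\sigma_y\rangle$ be the two-point function of the Ising model with couplings $\beta J_r/2$ on $\mathbb Z^d$. It equals the connection probability for $q=2$. The Ursell function $U_4$ satisfies the Lebowitz inequality [Leb] and Aizenman's tree diagram bound [Aiz]:
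$$0\ge U_4(x_1,x_2,x_3,x_4)\ge-2\sum_u\prod_{i=1}^4\Gamma(x_i-u).\tag{5.3}$$
The Ising susceptibility is finite below the critical point [ABF]. For finite-range couplings, finite susceptibility implies that $\phi^1_\Lambda(0\leftrightarrow\Lambda^c)$ decays exponentially in the radius of the box $\Lambda$ [Sim, Lie].

We also use [H2, Corollary 3.2]. For $q\ge1$ and couplings $\beta J_e$ on a transitive weighted graph,
$$\frac d{d\beta}\log\mathbb P(|K|\ge k)\ge\frac12\min_e\Bigl[\frac{J_e}{e^{\beta J_e}-1}\Bigr]\Bigl(\frac k{\mathbb E|K|}-1\Bigr).\tag{5.4}$$
As noted in [H1, Section 6.1], this applies to finite transitive graphs as well.

*Proof of Theorem 1.2.* In this proof constants may depend on $J$. Let $b=\beta_c(2)$, and let $\chi_I(\beta,r)=\sum_x\Gamma(x)$ be the free susceptibility of the cut-off Ising model on $\mathbb Z^d$. For $\beta<b$, differentiating and applying (5.3) gives
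$$\partial_s\chi_I\ge\frac{\beta T_r}2\,\chi_I^2\Bigl(1-\sum_yj_r(y)(\Gamma*\Gamma)(y)\Bigr).$$
The differentiation is justified by dominated convergence from finite volume, using the Lebowitz inequality.

The function $\Gamma$ is bounded by the critical two-point function of the full model. That function is in $\ell^2$, so its self-convolution vanishes at infinity. The last factor above is therefore at least $1/2$ for large $r$, uniformly in $\beta<b$. Integrating from $r$ to $\infty$ and letting $\beta\uparrow b$, we get $1/\chi_I(b,r)\ge bT_r/4$.

Write $T=T_r$, $\beta'=b(1+T/4)$ and $\beta''=b(1+T/8)$. By the Lebowitz inequality, $1/\chi_I$ is $\frac12$-Lipschitz in $\beta$, so $\chi_I(\beta',r)\le8/(bT)$. By (P1) and the exponential decay above, the susceptibility on the torus converges to $\chi_I(\beta',r)$ as $n\to\infty$. Thus, for $q=2$ and large $n$, we have $M_1\le9/(bT)$ for all $\beta\le\beta'$.

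Integrating (5.4) from $\beta''$ to $\beta'$, we conclude that at $\beta''$
$$M_1\le C/T,\qquad\mathbb P_r(|K|\ge k)\le e^{-cT^2k}\quad\text{for }k\ge C/T.\tag{5.5}$$
By (P1) and (P2), the bounds (5.5) hold for all $q\ge2$ and $\beta\le\beta''$.

Let $2<q\le3$ and $\beta\in\mathcal I:=(b/2,\beta'')$. Then $h=\tau^2r^{-\kappa}\le CT^2r^{-\kappa}$. Splitting according to whether $|K|\le T^{-2}r^{\kappa/2}$ and using (5.5), we get, for large $r$,
$$G(h)\le h^2\,\mathbb E\bigl[|K|^2e^{h|K|}\bigr]\le Ch^2T^{-3}r^{\kappa/2},\qquad\text{so}\qquad\frac{\tau G(h)}h\le Cr^{-\kappa/2}.$$
Hence the hydrodynamic condition holds at some large scale $r_0$ that does not depend on $q\in(2,3]$ or $\beta\in\mathcal I$. Since $\alpha<a$, (2.1) shows that (2.3) also holds when $r_0$ is large.

Finally, (P2) gives $\beta_c(q)\in\mathcal I$ whenever $2<q<2+T_{r_0}/4$. The theorem follows from Proposition 5.1. ∎

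## 6 Closing remarks and open problems

### 6.1 Finite-range models

Our proof uses the tail of the interaction even when it has finite variance. The last edges to be added are very long, and this is what makes their effect computable with the exact constant in (3.3). The bound on $\chi(\beta_c)$ and the interval in Theorem 1.2 both degenerate as the tail is removed.

**Problem 6.1.** Prove that, for some fixed $d$, the nearest-neighbour random-cluster model on $\mathbb Z^d$ has a discontinuous transition for every real $q>2$.

### 6.2 The range of parameters

When $\alpha<d/3$, Proposition 5.1 asks for information at only one large scale. For percolation, the tree-graph inequalities supply such information for free, but we know no substitute for $q>2$ away from the Ising point.

**Problem 6.2.** Prove Theorem 1.1 for every $\alpha<d/3$ and every $L\ge1$.

By analogy with [AP], discontinuity for all $q>2$ should persist up to $\alpha=d/2$ when $d\le3$. We expect the hydrodynamic condition to fail for $\alpha>d/3$ in these dimensions, so the cubic term would have to be replaced by something else.

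**Problem 6.3.** Determine the order of the transition for $q$ slightly larger than $2$ when $d=1$ and $1/3\le\alpha\le1/2$.
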